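\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\LL{\mathbb{L}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\bQ{\mathbf{Q}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\hB{\widehat B}
\def\eps{\varepsilon}
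\def\1{\mathbf{1}}
\newcommand{\cp}{\mathrm{Cap}}

\begin{document}
\title{\bf Localization of a Random Walk\\ Conditioned to Avoid Random Interlacements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a simple random walk on $\Z^d$, $d\ge3$, conditioned to avoid a typical realization
of random interlacements up to time $n$. This is the quenched model of a polymer in a melt,
left open by Asselah and Schapira. At every level $u$ below the percolation threshold, we find
the exact logarithmic asymptotics of the survival probability. We prove that the walk localizes
in a single Euclidean ball, determined by the environment, with radius of order
$(\log n)^{1/(d-2)}$, and we identify its limiting distribution in this ball. When $d\ge5$ and
$u$ tends to zero with $n$, we locate the folding threshold at $u\asymp(\log n)^{-2/(d-4)}$.
In particular, the transition of the annealed free energy at $u\asymp n^{-2/(d-2)}$ has no
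quenched counterpart.
\\

MSC 2020 \emph{subject classifications.} Primary 60K37, 60G50; secondary 60F10, 82B44.
\end{abstract}

\section{Introduction}\label{sec-intro}
Let $(S_n)_{n\ge0}$ be a simple random walk on $\Z^d$, $d\ge3$. We write $\bP_x$ for its law
when it starts from $x$, with $\bP=\bP_0$, and we set $\cR[k,n]:=\{S_k,\dots,S_n\}$ and
$\cR_n:=\cR[0,n]$. Let $\cI$ be Sznitman's interlacement set at level $u>0$ \cite{Sz10},
independent of the walk. It is the trace of a Poisson cloud of doubly infinite trajectories,
and its law $\PP$ is characterized by
\begin{equation}\label{def-RI}
\PP(\cI\cap A=\emptyset)=\exp\big(-u\,\cp(A)\big),\qquad A\subset\Z^d\text{ finite},
\end{equation}
where $\cp(A):=\sum_{x\in A}\bP_x(S_k\notin A\text{ for all }k\ge1)$ is the capacity.
The walk is killed at time $\tau:=\inf\{k\ge0: S_k\in\cI\}$. For a fixed realization of $\cI$,
the survival probability and the conditioned law are
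\[
Z_n:=\bP(\tau>n),\qquad \bQ_n:=\bP(\,\cdot\mid\tau>n).
\]
There is $u_*\in(0,\infty)$ such that the vacant set $\cV:=\Z^d\setminus\cI$ percolates for
$u<u_*$ and not for $u>u_*$ \cite{Sz10,SS09}. We denote by $\cC$ the union of its infinite
components. If $0\notin\cC$, then $Z_n$ decays at least exponentially. We therefore take
$u<u_*$ and work under $\PP_0:=\PP(\,\cdot\mid0\in\cC)$.

This model was proposed by Asselah and Schapira \cite{AS20}, to describe a polymer which
interacts by exclusion with a melt of other polymers. By \eqref{def-RI}, the annealed partition
function is $\EE[Z_n]=\bE[\exp(-u\,\cp(\cR_n))]$. It is thus governed by the lower deviations of
the capacity of the range, which are the subject of \cite{AS20}, and of \cite{AP25} in dimensions
four and five. For $d\ge5$, the estimates of \cite{AS20} give an annealed folding transition when
$u$ is of order $n^{-2/(d-2)}$. The quenched model is stated there as an open problem. Bouchot
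\cite{Bo25} later returned to these models, and determined the level at which interlacements
become visible to a random walk. We know of no earlier result on $Z_n$ or $\bQ_n$.

For \emph{independent} obstacles, the quenched problem has a long history. The survival
asymptotics are due to Sznitman \cite{Sz98} in the continuum and to Antal \cite{An95} on the
lattice. Sznitman showed that the particle ends up in one of $n^{o(1)}$ islands, and Ding and Xu
\cite{DX19} reduced this number to a power of $\log n$. They then proved that a single ball
carries the walk \cite{DX20}. Its distribution in that ball was found by Ding, Fukushima, Sun and
Xu \cite{DFSX21}. These works rely on independence and on the possibility of adding or removing
obstacles at a bounded cost. Interlacements have non-summable correlations, and they do not
have the finite energy property.

Here we solve the quenched problem for interlacements, in all dimensions $d\ge3$ and for all
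$u<u_*$.

\paragraph{Main results.}
Let $\omega_d$ be the volume of the unit ball of $\R^d$. Let $\mu$ be the principal Dirichlet
eigenvalue of $-\frac1{2d}\Delta$ in this ball, and let $\varphi\ge0$ be the corresponding
eigenfunction, extended by zero, with $\int\varphi^2=1$. The capacity of a discrete ball of radius
$r$ is equivalent to $\kappa r^{d-2}$, with $\kappa:=(d-2)\omega_d/2$. Set
\begin{equation}\label{def-rho}
\varrho=\varrho_n:=\Big(\frac{d\log n}{\kappa u}\Big)^{\frac1{d-2}}.
\end{equation}
The first result gives the survival probability.

\begin{theorem}\label{thm-Z}
Assume $d\ge3$ and $0<u<u_*$. Then $\PP_0$-almost surely,
\begin{equation}\label{eq-Z}
\lim_{n\to\infty}\frac{\varrho_n^2}{n}\,\log Z_n=-\mu .
\end{equation}
\end{theorem}

For instance, $-\log Z_n\sim\frac{2\pi^4}{243}\,u^2\,n/(\log n)^2$ in dimension three.
The second and main result describes the conditioned walk. We write $w\equiv k$ when the sum of
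the coordinates of $w\in\Z^d$ has the parity of $k$.

\begin{theorem}\label{thm-loc}
Assume $d\ge3$ and $0<u<u_*$. There are a constant $C$, a deterministic sequence $\eps_n\to0$,
and sites $x_n\in\Z^d$ depending only on $\cI$, such that the following limits hold in
$\PP_0$-probability. First, $\log|x_n|/\log n\to1$, and
\begin{equation}\label{eq-conf}
\bQ_n\big(|S_k-x_n|\le(\log n)^C\text{ for all }k\in[\eps_nn,n]\big)\longrightarrow1 .
\end{equation}
Second, uniformly in $k\in[\eps_nn,\,n-(\log n)^C]$,
\begin{equation}\label{eq-bulk}
\sum_{w\equiv k}\Big|\bQ_n(S_k=w)-\frac{2}{\varrho_n^{d}}\,
\varphi\Big(\frac{w-x_n}{\varrho_n}\Big)^2\Big|\longrightarrow0 .
\end{equation}
Third,
\begin{equation}\label{eq-end}
\sum_{w\equiv n}\Big|\bQ_n(S_n=w)-\frac{2}{\varrho_n^{d}\int\varphi}\,
\varphi\Big(\frac{w-x_n}{\varrho_n}\Big)\Big|\longrightarrow0 .
\end{equation}
\end{theorem}

In particular, the endpoint of the walk lies in the ball of center $x_n$ and radius $\varrho_n$
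with probability tending to one.

The last result concerns dilute melts in dimension $d\ge5$, which is the setting of \cite{AS20}.
Recall that $\cp(\cR_n)/n$ then converges almost surely to a constant $\gamma_d>0$ \cite{JO68}.

\begin{theorem}\label{thm-dilute}
Assume $d\ge5$, and let $u=u_n\to0$.
\begin{enumerate}
\item[(a)] If $u_n(\log n)^{2/(d-4)}\to\infty$, then \eqref{eq-Z} holds in $\PP_0$-probability,
and so do all the conclusions of Theorem \ref{thm-loc}.
\item[(b)] If $u_n(\log n)^{2/(d-4)}\to0$ and $nu_n/\log n\to\infty$, then, in probability under
$\PP$ and under $\PP_0$,
\[
\frac{\log Z_n}{n\,u_n}\longrightarrow-\gamma_d .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Part (b) covers $u_n=\beta n^{-2/(d-2)}$ for every $\beta>0$. At the scale of the annealed
transition, the quenched free energy is thus linear in $\beta$. The quenched walk folds only in a
much denser melt.
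\end{remark}

\begin{remark}
We do not treat the window $u_n\asymp(\log n)^{-2/(d-4)}$. For independent traps, the
corresponding window was studied by Merkl and W\"uthrich \cite{MW01}. Nor do we prove that the
ball of Theorem \ref{thm-loc} is entirely free of obstacles, which is known in the independent
case \cite{DFSX21}.
\end{remark}

\paragraph{Our approach.}
There are three steps. The first is a sharp estimate on the probability that the vacant set has
a small Dirichlet eigenvalue. As in Sznitman's enlargement of obstacles \cite{Sz98}, we sort
mesoscopic cells according to the capacity of the obstacles near them. A set $U$ of cells can be
transparent only if almost no trajectory hits it, which costs about $u\,\cp(U)$ (see
\cite{Sz23,LZ24} for related deviation estimates at a fixed level). The isocapacitary and
Faber--Krahn inequalities then select a ball.

The second step is a path decomposition, in the spirit of \cite{Sz98,DX19}. It shows that the
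walk travels to one of a few distant islands and stays there. The only percolation input is local
uniqueness in the whole supercritical phase \cite{DGRST,GRS25}.

The third step shows that one island beats all the others, and here we depart from earlier work.
Ding and Xu \cite{DX20} use the fluctuations of the cost of travelling to an island, which
requires a rate of convergence for this cost. We need no such estimate. Instead we prove that the
eigenvalue of an island is much less likely to be close to a given threshold than to be below it
(Proposition \ref{prop-hazard}). The randomness comes from the immediate backtracks of the
trajectories, which hide independent Bernoulli obstacles inside $\cI$. Backtracks were used for
other purposes in \cite{AS17,AS20}. The use of Sperner's argument on such free sites is borrowed
from the theory of the Anderson--Bernoulli model \cite{BK05,DS20}. Since the best island is an
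event of probability about $n^{-d}$ at any given place, we need many more than $\log n$
influential sites. The rigidity of the Faber--Krahn inequality provides exactly this.

\paragraph{Heuristics.}
A given ball of radius $r$ is vacant with probability about $\exp(-u\kappa r^{d-2})$. The walk
can reach $n^{d-o(1)}$ places at a negligible cost, so the largest vacant ball available has
radius $\varrho_n$. Staying there costs $\mu\varrho_n^{-2}$ per step. When $d\ge5$ and $u$ is
small, the walk may also ignore the melt, which costs $\gamma_du$ per step. The two costs are
comparable when $u\asymp(\log n)^{-2/(d-4)}$.

\paragraph{Organization.}
Section \ref{sec-prelim} collects notation and known results. Section \ref{sec-transfer} relates
small eigenvalues to capacities, and Theorem \ref{thm-Z} follows in Section \ref{sec-Z}.
Section \ref{sec-islands} contains the path decomposition, and Section \ref{sec-hazard} the
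estimate on thresholds. They are combined in Section \ref{sec-loc} to prove Theorem
\ref{thm-loc}. These sections also cover Theorem \ref{thm-dilute}(a). Part (b) is proved in
Section \ref{sec-dilute}.

\section{Preliminaries}\label{sec-prelim}
\subsection{Further notation}
Until the end of Section \ref{sec-loc}, either $u\in(0,u_*)$ is fixed, or $u=u_n$ is as in
Theorem \ref{thm-dilute}(a). In both cases we may assume $u\le u_0$ for a fixed $u_0<u_*$, so that
$\PP(0\in\cC)$ is bounded below. Moreover,
\begin{equation}\label{rho-bounds}
\varrho^{d-2}\ge c\log n,\qquad\varrho\le C\log n,\qquad\varrho^{d-4}=o(\log n).
\end{equation}
Statements are made for $n$ large enough. The constants $c,C>0$ may change from line to line.
All $o(\cdot)$ terms are deterministic, and uniform in the sites involved.

We write $B(x,r)$ and $D(x,r)$ for the sets of lattice points within distance $r$ of $x$, for the
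supremum norm $|\cdot|_\infty$ and for the Euclidean norm $|\cdot|$ respectively. Distances refer
to $|\cdot|_\infty$ by default. Paths have nearest-neighbor steps, and $|\gamma|$ is the number
of steps of $\gamma$. Let $P$ be the transition operator of the walk, $P_A$ its restriction to
$\ell^2(A)$, and $\|\cdot\|$ the norm of $\ell^2(\Z^d)$. The Dirichlet form is
\[
\cE(f):=\langle f,(1-P)f\rangle=\frac1{2d}\sum_{\{v,w\}:\,v\sim w}(f(v)-f(w))^2\le2\|f\|^2,
\]
and $\cE(f,g)$ is the associated bilinear form. For finite $A$, let
$\lambda(A)\le\lambda_2(A)$ be the two smallest eigenvalues of $1-P_A$, with
$\lambda(\emptyset)=1$. A \emph{ground state} of $A$ is a nonnegative unit eigenfunction $\phi$
for $\lambda(A)$, extended by zero. One has
\begin{equation}\label{stay}
\frac{\phi(v)}{\max\phi}\,(1-\lambda(A))^t\le\bP_v(\cR_t\subset A)\le|A|^{1/2}(1-\lambda(A))^t .
\end{equation}
We recall that $\lambda(D(0,r))\sim\mu r^{-2}$. We also use the IMS localization formula
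\begin{equation}\label{IMS}
\lambda(A)\ge\min_{x\in L\Z^d}\lambda\big(A\cap B(x,2L)\big)-CL^{-2},
\end{equation}
which comes from a partition of unity $\sum_x\chi_x^2=1$ at scale $L$, and the following
consequence of the Sobolev inequality: for finitely supported $f$,
\begin{equation}\label{sob}
\sum_{v\in A}f(v)^2\le C|A|^{2/d}\,\cE(f).
\end{equation}
Finally, let $\tilde f$ be the multilinear interpolation of $f$ on unit cubes, and let
$\bar f(x):=f(\lfloor x\rfloor)$. Jensen's inequality and the equivalence of norms on each cube give
\begin{equation}\label{interp}
c\,\cE(f)\le\frac1{2d}\int|\nabla\tilde f|^2\le\cE(f),\qquad
\int(\tilde f-\bar f)^2\le C\cE(f),\qquad\|f\|^2\le C\int\tilde f^2 .
\end{equation}

\subsection{On the capacity}
We refer to \cite{LL10} for the facts below. Let $G$ be Green's function. It satisfies
$G(x)\le C(1+|x|)^{2-d}$ and
\begin{equation}\label{EG}
\sup_{x,y}\bE_x[G(S_t-y)]\le C(1+t)^{1-d/2}.
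\end{equation}
The capacity of $A$ is the minimum of $\cE(h)$ over the functions $h$ which equal $1$ on $A$ and
vanish at infinity. For any nonzero measure $\nu$ on $A$,
\begin{equation}\label{cap-var}
\cp(A)\ge\frac{\nu(A)^2}{\langle\nu,G\nu\rangle}\ge2\nu(A)-\langle\nu,G\nu\rangle .
\end{equation}
The equilibrium measure $e_A\le\1_A$ has mass and energy both equal to $\cp(A)$. Taking
$\nu=e_A+e_{A'}$ bounds the cross-term of two disjoint sets:
\begin{equation}\label{cross}
\cp(A)+\cp(A')-\cp(A\cup A')\le C\,\cp(A)\,\cp(A')\,\mathrm{dist}(A,A')^{2-d}.
\end{equation}
The isocapacitary inequality \cite{PS51} states that $\frac1{2d}\int|\nabla h|^2\ge\kappa r^{d-2}$
if $h$ vanishes at infinity and equals $1$ on a set of volume $\omega_dr^d$. Apply it to the
interpolated equilibrium potential of a union $U$ of $m$ disjoint lattice cubes with $\ell^d$
points each. By \eqref{interp},
\begin{equation}\label{isocap}
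\cp(U)\ge\kappa\,\big(m(\ell-1)^d/\omega_d\big)^{1-2/d}.
\end{equation}

\subsection{On the vacant set}
The trajectories which hit a finite set $U$ form a Poisson process of total mass $u\,\cp(U)$
\cite{Sz10}. Each of them enters $U$ at a point with law $e_U/\cp(U)$. Given this point, its
future is a simple random walk, independent of its past.

The next result combines \cite{DGRST} for (i) and \cite[Theorem 1.1]{GRS25} for (ii).

\begin{theorem}[\cite{DGRST,GRS25}]\label{thm-LU}
Let $u_0<u_*$. There are $c_1,C>0$ such that, for all $u\le u_0$ and $L\ge1$, the following holds
with probability at least $1-C\exp(-L^{c_1})$:
(i) $\cV\cap B(0,L)$ has a component of diameter at least $L/5$;
(ii) any two components of $\cV\cap B(0,L)$ of diameter at least $L/10$ are connected in
$\cV\cap B(0,2L)$.
\end{theorem}

We fix three scales, all bounded by powers of $\log n$:
\[
R_0:=\big\lceil(\log n)^{\max(2,\,2/c_1)}\big\rceil,\qquad M:=R_0^{d+1},\qquad R:=R_0^{d+3}.
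\]
Let $\cU$ be the event that (i) holds with $L=R_0$, and (ii) with $L=2R_0$, around every site of
$B(0,3n)$. Then $\PP(\cU^c)$ decays faster than any power of $n$.

\begin{lemma}\label{lem-connect}
Assume $\cU$. Let $\pi$ be a path in $B(0,3n)$ from $v$ to $w$, and suppose that each of $v,w$ is
joined in $\cV$ to a site at distance $R_0$ from it. Then $v$ and $w$ are joined by a
self-avoiding path in $\cV$ which stays within distance $4R_0$ of $\pi$. Its length is at most
$CR_0^d(|\pi|+1)$.
\end{lemma}
\begin{proof}
For $z$ on $\pi$, let $K_z$ be a component given by (i) in $B(z,R_0)$. By (ii), $K_z$ and $K_{z'}$
are connected in $\cV\cap B(z,4R_0)$ when $z\sim z'$. In the same way, $v$ is connected to $K_v$
and $w$ to $K_w$.
\end{proof}

\subsection{On the Faber--Krahn inequality}
We use the stability theorem of \cite{BDV15}. If $O\subset\R^d$ is open with finite volume, and
$\mu(O)$ is its principal eigenvalue for $-\frac1{2d}\Delta$, then
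\begin{equation}\label{FK}
|O|^{2/d}\mu(O)-\omega_d^{2/d}\mu\ge c\,\inf_{D}\big(|O\triangle D|/|O|\big)^2,
\end{equation}
where $D$ ranges over the balls of volume $|O|$. For $a\in\Z^d$, set
$\varphi_{a,r}(v):=r^{-d/2}\varphi((v-a)/r)$.

\begin{lemma}\label{lem-shape}
For every $\eps>0$ there is $\eps'>0$ with the following property. Let $r\ge1/\eps'$, let
$U\subset\Z^d$ satisfy $|U|\le(1+\eps')\omega_dr^d$, and let $a$ minimize $|U\triangle D(a,r)|$.
If $f$ is finitely supported, with
\[
\|f\|=1,\qquad\sum_{v\notin U}f(v)^2\le\eps',\qquad r^2\cE(f)\le\mu+\eps',
\]
then $|U\triangle D(a,r)|\le\eps r^d$ and $r^2\cE(f)\ge\mu-\eps$, and for one choice of sign,
\[
\|f\pm\varphi_{a,r}\|^2+r^2\cE(f\pm\varphi_{a,r})\le\eps .
\]
\end{lemma}
\begin{proof}
It suffices to consider a sequence of data with $\eps'\to0$. Let $F(x):=r^{d/2}\tilde f(rx)$ and
$\Omega:=r^{-1}(U+[0,1)^d)$. By \eqref{interp}, $\int F^2\to1$, $\int_{\Omega^c}F^2\to0$, and
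$\frac1{2d}\int|\nabla F|^2\le\mu+o(1)$. Choose $t\to0$ such that
$t^{-2}\int_{\Omega^c}F^2\to0$, and set $F':=(|F|-t)_+$ and $O:=\{F'>0\}$. Then
$|O|\le\omega_d+o(1)$, and
\[
\int(|F|-F')^2\le t^2|\Omega|+\int_{\Omega^c}F^2\to0 .
\]
Hence $\mu(O)\le\mu+o(1)$. By \eqref{FK}, after a translation, the symmetric difference between
$O$ and the unit ball has volume $o(1)$. By the H\"older and Sobolev inequalities, the $L^2$ mass
of $F'$ outside this ball tends to zero, and so does that of $F$. By Rellich's theorem, any
subsequence of $F$ has a further subsequence converging in $L^2$. The limit belongs to $H^1_0$ of
the ball, has norm one, and has energy at most $\mu$. So it is $\pm\varphi$. The energies then
converge, and the convergence holds in $H^1(\R^d)$.

By \eqref{interp}, this gives the last two conclusions with some center $a'$ in place of $a$.
It follows that $\sum_{v\notin U}\varphi_{a',r}(v)^2\to0$. Since $\varphi>0$ in the open unit
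ball, $U$ contains all but $o(r^d)$ points of $D(a',r)$. Hence $|U\triangle D(a',r)|=o(r^d)$.
This forces $|a-a'|=o(r)$, and we may replace $a'$ by $a$.
\end{proof}

\section{Transfer of small eigenvalues to the capacity}\label{sec-transfer}
A finitely supported function $f$ is called \emph{admissible} if every site of $\cI$ is a zero of
$f$ or a neighbor of a zero of $f$. This includes the functions vanishing on $\cI$. The extra room
is needed in Section \ref{sec-hazard}. The next result says that admissible functions of low energy
live on a random set $\cT$, whose volume has explicit tails.

\begin{proposition}\label{prop-T}
There are a sequence $\eta=\eta_n\to0$, with $\eta\ge(\log n)^{-1/2}$, and random sets
$\cT=\cT_n\subset\Z^d$, with the following properties. For every admissible $f$,
\begin{equation}\label{outside-T}
\sum_{v\notin\cT}f(v)^2\le\eta\,\varrho^2\,\cE(f).
\end{equation}
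For every $s\in[1/2,2]$ and every box $B$ of radius at most $R$,
\begin{equation}\label{tail-T}
\PP\big(|\cT\cap B|\ge s\,\omega_d\varrho^d\big)\le p(s):=n^{-d(1-3\eta)s^{1-2/d}} .
\end{equation}
For two such boxes at distance at least $R_0$, the probability that both events occur is at most
$p(s)^2$.
\end{proposition}

We first keep $\eta\in(0,1/4)$ fixed. Given an integer $\ell\ge2$, a \emph{cell} is a translate of
$[0,\ell)^d\cap\Z^d$ by a vector of $\ell\Z^d$. Given an integer $K\ge1$, let $\square'$ and
$\square''$ be the neighborhoods of radius $K\ell$ and $2K\ell$ of the cell $\square$. We say that
$\square$ is \emph{transparent} if
\[
\cp(\cI\cap\square')<\frac{\ell^{d-2}}{2K}.
\]
Set $N_\ell:=1$ if $d=3$, $N_\ell:=\lceil\log\ell\rceil$ if $d=4$, and $N_\ell:=\ell^{d-4}$ if
$d\ge5$. The following lemma uses an energy bound for the capacity of several walks, as in
\cite{RS12}.

\begin{lemma}\label{lem-transparent}
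There is $K=K(\eta,d)$ such that, for any $m$ cells with union $U$,
\[
\PP(\text{the $m$ cells are transparent})\le\eta^{-mN_\ell}\exp\big(-(1-2\eta)\,u\,\cp(U)\big).
\]
\end{lemma}
\begin{proof}
Let $X^1,\dots,X^{\mathcal N}$ be the trajectories which hit $U$, started at their entrance in $U$,
and let $\nu_j:=\sum_{\ell^2\le t<2\ell^2}\delta_{X^j_t}$. We examine them in turn. Suppose that
$X^j$ starts in the cell $\square$, and let $J$ be the set of previously accepted walks which
started in $\square$. We \emph{accept} $X^j$ if it stays in $\square'$ up to time $2\ell^2$, and
\[
\langle\nu_j,G\nu_j\rangle\le KN_\ell\,\ell^{6-d},\qquad
\sum_{i\in J}\langle\nu_i,G\nu_j\rangle\le K|J|\,\ell^{6-d}.
\]
By \eqref{EG}, the conditional expectations of the two left-hand sides, given the previous walks and
$X^j_0$, are at most $CN_\ell\ell^{6-d}$ and $C|J|\ell^{6-d}$. By Markov's inequality and the maximal
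inequality, we can choose $K$ so that the conditional probability of rejection is at most $\eta$.

Suppose that $N_\ell$ accepted walks start in $\square$. The sum of the measures $\nu_j$ of the
first $N_\ell$ of them is supported in $\cI\cap\square'$. It has mass $N_\ell\ell^2$ and energy at
most $2KN_\ell^2\ell^{6-d}$. By \eqref{cap-var}, $\square$ is not transparent. So if all the cells
are transparent, the number $\mathcal N'$ of accepted walks is at most $mN_\ell$. Finally,
\[
\EE\big[\eta^{\mathcal N'}\big]\le\EE\big[(2\eta)^{\mathcal N}\big]=e^{-(1-2\eta)u\cp(U)},
\]
and we conclude by Markov's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-T}]
Keep $\eta$ fixed, take $K$ as above, and let $\cT$ be the union of the transparent cells.

Consider a cell $\square$ which is not transparent. Let $f_\square$ be the mean of $f$ on
$\square''$, and $\cE_\square(f)$ the part of $\cE(f)$ coming from the edges of $\square''$. Let
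$\chi$ be a cutoff function with Lipschitz constant $C/\ell$, equal to $1$ on $\square'$ and
supported in the interior of $\square''$. The function $\chi(f_\square-f)+\chi f\1_{\cI}$ equals
$f_\square$ on $\cI\cap\square'$. The definition of transparency and the Poincar\'e inequality in
$\square''$ give
\[
\frac{\ell^{d-2}}{2K}\,f_\square^2\le\cE\big(\chi(f_\square-f)+\chi f\1_\cI\big)
\le C_K\,\cE_\square(f)+4\sum_{v\in\cI\cap\square''}f(v)^2 .
\]
Using the Poincar\'e inequality again and summing over cells, we get
\[
\sum_{v\notin\cT}f(v)^2\le C_K\,\ell^2\Big(\cE(f)+\sum_{v\in\cI}f(v)^2\Big).
\]
If $f$ is admissible, the last sum is at most $4d\,\cE(f)$. So \eqref{outside-T} holds with
$\ell:=\lfloor c_\eta\varrho\rfloor$, for a small enough $c_\eta\in(0,1)$.

If $|\cT\cap B|\ge s\omega_d\varrho^d$, then $m:=\lceil s\omega_d\varrho^d/\ell^d\rceil$ transparent
cells meet $B$. Since $m$ is bounded, there are $n^{o(1)}$ choices for these cells, and
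$\eta^{-mN_\ell}=n^{o(1)}$ by \eqref{rho-bounds}. By \eqref{isocap} and \eqref{def-rho}, their union
$U$ satisfies
\[
u\,\cp(U)\ge(1-o(1))\,s^{1-2/d}\,d\log n .
\]
Lemma \ref{lem-transparent} now gives \eqref{tail-T} for $n\ge n_0(\eta)$. For two boxes we apply the
lemma to the $2m$ cells together. The cross-term \eqref{cross} is
$O(\varrho^{2d-4}R_0^{2-d})=o(\varrho^{d-2})$, so the exponent doubles. It remains to let
$\eta=\eta_n$ tend to zero slowly enough.
\end{proof}

We say that $x\in\Z^d$ is \emph{regular} if $|\cT\cap B(x,R)|\le(1+20\eta)\omega_d\varrho^d$.
Since $(1-3\eta)(1+20\eta)^{1/3}\ge1+\eta$ for small $\eta$, \eqref{tail-T} gives
\begin{equation}\label{all-regular}
\PP\big(\text{all sites of $B(0,3n)$ are regular}\big)\ge1-Cn^{-d\eta}.
\end{equation}
Let $a(x)$ minimize $|(\cT\cap B(x,R))\triangle D(a,\varrho)|$ over $a\in\Z^d$, and write
$\varphi_a:=\varphi_{a,\varrho}$. A function $f$ is \emph{near-optimal at $x$} if it is nonnegative,
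admissible and supported in $B(x,R)$, with $\|f\|=1$ and $\varrho^2\cE(f)\le\mu+o(1)$.

\begin{corollary}\label{cor-regular}
There is $c_0>0$ such that the following holds for every regular $x$, with $a=a(x)$.
\begin{enumerate}
\item[(a)] If $A\subset\cV\cap B(x,R)$, then $\varrho^2\lambda(A)\ge\mu-o(1)$ and
$\varrho^2\lambda_2(A)\ge\mu+c_0$.
\item[(b)] If $f$ is near-optimal at $x$, then
\[
\|f-\varphi_a\|^2+\varrho^2\cE(f-\varphi_a)=o(1),\qquad
|(\cT\cap B(x,R))\triangle D(a,\varrho)|=o(\varrho^d).
\]
\end{enumerate}
\end{corollary}
\begin{proof}
By \eqref{outside-T}, Lemma \ref{lem-shape} applies with $U=\cT\cap B(x,R)$. This gives (b) and the
bound on $\lambda(A)$. For $\lambda_2(A)$, take for $c_0$ the value of $\eps'$ associated with
$\eps=1/10$. Two orthonormal functions cannot both be within distance $\sqrt{1/10}$ of
$\pm\varphi_a$.
\end{proof}

\section{The survival probability}\label{sec-Z}
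\subsection{Upper bound}
On the event in \eqref{all-regular}, Corollary \ref{cor-regular}(a) and \eqref{IMS} with $L=R_0$ give
\begin{equation}\label{global-lambda}
\lambda\big(\cV\cap B(0,2n)\big)\ge(\mu-o(1))\varrho^{-2}.
\end{equation}
By \eqref{stay}, it follows that $\log Z_n\le-(\mu-o(1))\,n\varrho^{-2}$.

\subsection{Lower bound}
Fix a small $\eps>0$, and set $r:=(1-3\eps)\varrho$. Let $E_x$ be the event that
$D(x,r)\subset\cV$ and that $x$ is joined in $\cV$ to a site at distance $R_0$.

\begin{lemma}\label{lem-pocket}
With probability at least $1-Cn^{-\eps/2}$, the event $E_x$ occurs for some $x\in B(0,n^{1-\eps})$.
\end{lemma}
\begin{proof}
Conditioning on $D(x,r)\subset\cV$ amounts to deleting the trajectories which hit $D(x,r)$, and this
only helps the connection. Hence
\[
\PP(E_x)\ge e^{-u\cp(D(0,r))}\,\PP(0\in\cC)\ge n^{-d(1-3\eps)-o(1)}.
\]
Let $x\ne x'$ be two points of the grid $\lfloor n^\eps\rfloor\Z^d\cap B(0,n^{1-\eps})$. Split the
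trajectories into those which hit $B(x,R_0)$ but not $B(x',R_0)$, those which do the opposite, and
those which hit both boxes. These three Poisson processes are independent. The mass of the third
is $u$ times the cross-term \eqref{cross} of the two boxes, which is at most $n^{-\eps/2}$. Let $p$
be the probability that $E_x$ holds for the first process alone, and define $p'$ likewise. By
monotonicity, $\PP(E_x\cap E_{x'})\le pp'$. On the other hand, $\PP(E_x)\ge p\exp(-n^{-\eps/2})$,
and similarly for $x'$. Thus
\[
\PP(E_x\cap E_{x'})\le(1+Cn^{-\eps/2})\,\PP(E_x)\,\PP(E_{x'}).
\]
The expected number of grid points where $E_x$ occurs is at least $n^{d\eps-o(1)}$, and Chebyshev's
inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Z}]
Assume that $\cU$ holds, that $0\in\cC$, and that $x$ is as in Lemma \ref{lem-pocket}. By Lemma
\ref{lem-connect}, a vacant path of length at most $CR_0^dn^{1-\eps}$ leads from $0$ to the maximum
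of the ground state of $D(x,r)$. Let the walk follow this path and then stay in $D(x,r)$. By
\eqref{stay},
\[
\log Z_n\ge-CR_0^dn^{1-\eps}+n\log\big(1-\lambda(D(0,r))\big)\ge-(1+C\eps)\,\mu n\varrho^{-2}.
\]
Together with the upper bound, this proves \eqref{eq-Z} in $\PP_0$-probability, also in the setting
of Theorem \ref{thm-dilute}(a).

For fixed $u$, the exceptional probabilities are at most $C\exp(-\sqrt{\log n})$. They are summable
along $n_k:=\lceil\exp\sqrt k\rceil$. Since $n_{k+1}/n_k\to1$ and $Z_n$ is nonincreasing, the
convergence holds almost surely.
\end{proof}

\section{Reduction to islands}\label{sec-islands}
\subsection{The islands}
By Section \ref{sec-Z}, we can fix a sequence $\theta=\theta_n\to0$, with
$\theta\ge(\log n)^{-1/2}$, such that with $\PP_0$-probability tending to one,
\begin{equation}\label{sharp}
\lambda\big(\cV\cap B(0,2n)\big)\ge(1-\theta^2)\mu\varrho^{-2}\qquad\text{and}\qquad
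Z_n\ge\big(1-(1+\theta^2)\mu\varrho^{-2}\big)^n .
\end{equation}
Define the levels
\[
g:=\theta\mu\varrho^{-2},\qquad\lambda^{(k)}:=\mu\varrho^{-2}+kg\quad(1\le k\le5),
\]
and note that $g\ge(\log n)^{-3}$. For $x$ in the grid $\LL:=R_0\Z^d\cap B(0,2n)$, set
\[
B_x:=B(x,10R_0),\qquad\hB_x:=B(x,R),\qquad\lambda_x:=\lambda(\cC\cap\hB_x),\qquad\beta_x:=1-\lambda_x,
\]
and let $H_x$ be the hitting time of $B_x$. We say that $x$ is \emph{active} if
$\lambda(\cC\cap B(x,2R_0))\le\lambda^{(5)}$.

Let $\alpha:=1/(10d)$. Let $\cG$ be the event that no active point lies in $B(0,n^{1-\alpha})$, and
that no two active points are at a distance in $(5R_0,n^{1-\alpha}]$.

\begin{lemma}\label{lem-sparse}
For $x\in\LL$, $\PP(x\text{ is active})\le n^{-d+o(1)}$. The number $N$ of active points satisfies
$\EE[N^2]\le n^{o(1)}$. Moreover, $\PP(\cG^c)\le n^{-1/10+o(1)}$.
\end{lemma}
\begin{proof}
If $x$ is active, then $|\cT\cap B(x,2R_0)|\ge(1-o(1))\omega_d\varrho^d$, by \eqref{outside-T} and
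Lemma \ref{lem-shape}. Proposition \ref{prop-T} gives the first bound. It also shows that two points
at distance more than $5R_0$ are both active with probability at most $n^{-2d+o(1)}$. The other two
bounds follow by summation.
\end{proof}

The rest of this section is deterministic. \emph{We assume that $\cU$ and $\cG$ hold and that
$0\in\cC$.} The active points then form clusters of diameter at most $5R_0$, at mutual distances
larger than $n^{1-\alpha}$. Choose one point in each cluster, in an arbitrary way. The chosen points
are called \emph{islands}, and they form a set $\cX$ with $|\cX|\le Cn^{1/10}$. The walk
\emph{visits} the island $x$ when it hits $B_x$. An island $x$ is \emph{deep} if
$\lambda_x\le\lambda^{(2)}$ and $B_x$ meets $B(0,n)$.

Let $\cO:=(\cC\cap B(0,3n/2))\setminus\bigcup_{x\in\cX}B_x$. For every active point $z$, the box
$B(z,2R_0)$ is disjoint from $\cO$. Hence \eqref{IMS} gives
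\begin{equation}\label{bulk}
\lambda(\cO)\ge\lambda^{(5)}-CR_0^{-2}\ge\lambda^{(4)}.
\end{equation}

\subsection{Basic estimates}
We cut a path into phases. An \emph{inner phase} starts when the walk visits an island $x$, and ends
when it exits $B(x,R/2)$. An \emph{outer phase} then starts, and lasts until the next visit to an
island. The path begins with an outer phase, possibly of duration zero, and the last phase is cut
at the final time. The \emph{outer time} is the total duration of the outer phases.

\begin{lemma}\label{lem-upper}
Let $1-\lambda^{(3)}\le\beta\le1$, $t\le n$ and $L\ge0$. Consider the event that, up to time $t$, the
walk stays in $\cC\cap B(0,n)$, visits only islands $x$ with $\beta_x\le\beta$, and has outer time at
least $L$. From any starting point, its probability is at most $n^C\beta^te^{-gL/2}$.
\end{lemma}
\begin{proof}
By \eqref{stay} and \eqref{bulk}, an inner phase of given duration $s$ has probability at most
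$n^d\beta^s$, and an outer phase at most $n^d\beta^se^{-gs}$. Every outer phase, except possibly the
first and the last, lasts at least $R/3$. So a path with outer time $L'$ has at most $6L'/R+3$
phases. We use the Markov property and sum over the durations of the phases. The paths with outer
time $L'$ contribute at most
\[
\beta^t\,e^{-gL'}\sum_{j\le6L'/R+3}n^{(d+2)j}\le n^C\beta^te^{-gL'/2},
\]
because $\log n=o(gR)$. It remains to sum over $L\le L'\le n$.
\end{proof}

\begin{lemma}\label{lem-lower}
Let $x$ be an island such that $\lambda_x\le\lambda^{(3)}$ and $B_x$ meets $B(0,n)$. Let $\phi$ be a
ground state of $\cC\cap\hB_x$. For all $v\in\cC\cap B_x$ and $t\ge0$,
\[
\phi(v)\ge e^{-M}\qquad\text{and}\qquad\bP_v(\cR_t\subset\cC\cap\hB_x)\ge e^{-M}\beta_x^t .
\]
\end{lemma}
\begin{proof}
The function $\phi\1_{B_x^c}$ is supported in $\cO$. By \eqref{bulk},
\[
1-\lambda^{(3)}\le\langle\phi,P\phi\rangle\le1-\lambda^{(4)}+3\|\phi\1_{B_x}\|.
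\]
So $\phi(w)\ge g/(3|B_x|)$ for some $w\in\cC\cap B_x$. By Lemma \ref{lem-connect}, $v$ is joined to $w$
by a self-avoiding path in $\cC\cap B(x,14R_0)$, which has at most $CR_0^d$ steps. Since
$\phi\ge P\phi$ on $\cC\cap\hB_x$, the value of $\phi$ drops by a factor at most $2d$ at each step.
This gives the first bound, and the second follows from \eqref{stay}.
\end{proof}

In particular, for $x$ as in Lemma \ref{lem-lower}, the strong Markov property gives
\begin{equation}\label{go-stay}
\bE\big[\beta_x^{\,n-H_x};\ H_x\le n,\ H_x<\tau\big]\le e^MZ_n .
\end{equation}

\subsection{The path decomposition}
Let $Y$ be the island with the largest $\beta_x$ among those visited up to time $n$, if there is
any. In case of a tie, we take the one visited first. For $x\in\LL$ with $0\notin B_x$, and
$\lambda\le1$, set
\begin{equation}\label{def-A}
A_x(\lambda):=\bE\big[(1-\lambda)^{n-H_x};\ H_x\le n/2,\ H_x<\tau\big],\qquad
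Z^{(x)}:=\bP(\tau>n,\ H_x>n).
\end{equation}
Thus $A_x(\lambda)$ is the weight of going to $x$ and then being killed at rate $\lambda$, while
$Z^{(x)}$ is the weight of avoiding $x$.

\begin{proposition}\label{prop-path}
One has
\begin{equation}\label{no-deep}
\bP(\tau>n,\text{ no deep island is visited})\le n^C(1-\lambda^{(2)})^n .
\end{equation}
Let $y$ be a deep island, and let $\Omega_y:=\{\tau>n,\ Y=y\}$. Then
\begin{enumerate}
\item[(a)] $A_y(\lambda_y)\le e^MZ_n$ and $\bP(\Omega_y,\ H_y\le n/2)\le n^CA_y(\lambda_y)$;
\item[(b)] $\bP(\Omega_y,\ \cR[H_y,n]\not\subset\hB_y)\le e^{-M}Z_n$;
\item[(c)] $\bP(\Omega_y)\le2e^{R^3}Z^{(x)}$ for every island $x\ne y$;
\item[(d)] if \eqref{sharp} holds, then $\bP(\Omega_y,\ H_y>\sqrt\theta\,n)\le e^{-n^{1/4}}Z_n$.
\end{enumerate}
\end{proposition}
\begin{proof}
The bound \eqref{no-deep} is Lemma \ref{lem-upper} with $\beta=1-\lambda^{(2)}$. On $\Omega_y$, the same
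lemma applies after time $H_y$, with $\beta=\beta_y$. Together with \eqref{go-stay}, this gives (a). A
path which starts in $B_y$ and leaves $\hB_y$ has outer time at least $R/3$. So the probability in (b)
is at most $n^Ce^{-gR/6}e^MZ_n$, and (b) follows since $M=o(gR)$.

\emph{A bypass estimate.} Fix an island $x\ne y$, a number $\beta'\in[1-\lambda^{(3)},\beta_y]$, and
$t_0\ge0$. Let $E$ be the event that $\Omega_y$ holds, that the walk hits $\hB_x$ before time $H_y$,
that the first and last times it does so differ by at least $t_0$, and that every island $z$ visited
before $H_y$ has $\beta_z\le\beta'$. We claim that
\begin{equation}\label{bypass}
\bP(E)\le e^{R^3}(\beta'/\beta_y)^{t_0}\,Z^{(x)}.
\end{equation}
Give a path $\gamma$ the weight $\mathsf w(\gamma):=(2d\beta_y)^{-|\gamma|}$. Let $\Gamma_k$ be the set
of vacant paths of length $k$ which go from $0$ to $B_y$ and avoid $B_x$. For $k\le n+R^2$,
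\begin{equation}\label{Gamma}
\beta_y^n\sum_{\gamma\in\Gamma_k}\mathsf w(\gamma)\le e^{2R^2}Z^{(x)}.
\end{equation}
Indeed, if $k\le n$ we extend the paths inside $\hB_y$ using Lemma \ref{lem-lower}, and if $k>n$ we cut
them at time $n$.

On $E$, write the path up to time $H_y$ as $\gamma_1\gamma_2\gamma_3$, where $\gamma_2$ runs from the
first to the last point in $\hB_x$. Call these points $v$ and $w$. Lemma \ref{lem-upper}, applied
after time $H_y$, gives
\[
\bP(E)\le n^C\beta_y^n\sum\mathsf w(\gamma_1)\,\mathsf w(\gamma_2)\,\mathsf w(\gamma_3).
\]
Given $\gamma_1$ and $\gamma_3$, the same lemma bounds the sum of $\mathsf w(\gamma_2)$ by
$n^C(\beta'/\beta_y)^{t_0}$. Now $v$ and $w$ lie in $\cC$, on the boundary of $\hB_x$. We apply Lemma
\ref{lem-connect} to a path of length at most $CR$ running along this boundary. It provides a vacant
path $\pi_{v,w}$ from $v$ to $w$ which avoids $B_x$ and has length at most $R^2$. In particular
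$\mathsf w(\pi_{v,w})\ge(2d)^{-R^2}$. The path $\gamma_1\pi_{v,w}\gamma_3$ belongs to $\Gamma_k$ for some
$k\le n+R^2$, and it comes from at most $(n+1)^2$ pairs $(\gamma_1,\gamma_3)$. So \eqref{bypass}
follows from \eqref{Gamma}.

\emph{Proof of (c).} For the paths which hit $\hB_x$ before $H_y$, use \eqref{bypass} with
$\beta'=\beta_y$ and $t_0=0$. For the others, use Lemma \ref{lem-upper} after time $H_y$, and then
\eqref{Gamma}.

\emph{Proof of (d).} Set $\beta':=\beta_y(1-n^{-1/2})\ge1-\lambda^{(3)}$. We distinguish three kinds of
paths in $\Omega_y\cap\{H_y>\sqrt\theta\,n\}$.

First, suppose that the outer time up to time $n$ exceeds $8\theta n$. We apply Lemma \ref{lem-upper}
with $\beta=1-(1-\theta^2)\mu\varrho^{-2}$. By \eqref{sharp}, $\beta$ is at least $\beta_x$ for every
island $x$ within reach, and $\beta^n\le e^{3\theta gn}Z_n$. So these paths contribute at most
$n^Ce^{-\theta gn}Z_n$.

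Second, suppose that an island $x\ne y$ with $\beta_x>\beta'$ is visited before $H_y$. After time
$H_x$, the path goes from $B_x$ to $B_y$, so its outer time is at least $n^{1-\alpha}/2$. By Lemma
\ref{lem-upper} and \eqref{go-stay}, the contribution for a given $x$ is at most
\[
n^Ce^{-gn^{1-\alpha}/4}\,\bE\big[\beta_y^{\,n-H_x};\ H_x\le n,\ H_x<\tau\big]
\le n^Ce^{-gn^{1-\alpha}/4}\,e^{2\sqrt n+M}Z_n .
\]

In the remaining case, at least $\sqrt\theta\,n/2$ steps before time $H_y$ belong to inner phases. As
$|\cX|\le Cn^{1/10}$, the walk spends more than $n^{4/5}+1$ steps in $\hB_x$ before $H_y$, for some
island $x\ne y$. By \eqref{bypass} with $t_0=n^{4/5}$, the contribution for a given $x$ is at most
$\exp(R^3-n^{3/10})Z_n$. Summing all these bounds proves (d).
\end{proof}

\section{Eigenvalues near a threshold}\label{sec-hazard}
Set $\delta:=n^{-1/2}$. The aim of this section is the following estimate.

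\begin{proposition}\label{prop-hazard}
Let $x\in\LL$, and let $T$ be a random variable with values in $[-\infty,\infty)$ which depends only on
$\cI\setminus B(x,3R_0)$. Then, uniformly in $x$ and $T$,
\[
\PP\big(x\text{ is active and regular},\ |\lambda_x-T|\le\delta\big)\le
o(1)\cdot\PP\big(x\text{ is active},\ \lambda_x<T-\delta\big)+n^{-2d}.
\]
\end{proposition}

\subsection{Free sites}
Fix $x\in\LL$ and $b\in\{0,1,2\}^d$. Let $F=F_b:=(b+3\Z^d)\cap B(x,3R_0)$, and $q:=(2d)^{-2}$.

\begin{lemma}\label{lem-free}
There are a $\sigma$-field $\cF=\cF_b$ and an $\cF$-measurable set $\cI'$ with the following property.
Let $F'$ be the set of sites of $F\setminus\cI'$ which have a neighbor in $\cI'$. Then
\[
\cI=\cI'\cup\{z\in F':\xi_z=1\},
\]
where, given $\cF$, the variables $(\xi_z)_{z\in F'}$ are independent and Bernoulli with parameter $q$.
\end{lemma}
\begin{proof}
List the trajectories which hit $B(x,3R_0+2)$, and consider their futures after the entrance in this
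box. They are independent simple random walks started outside $F$. Two sites of $F$ are never adjacent
and never share a neighbor. So we can cut each walk into \emph{moves} between sites of $F^c$: a move is
either a step outside $F$, or two steps through a site of $F$. A move $v\to z\to v$ with $z\in F$ is
called a \emph{backtrack}. Erasing all the backtracks leaves a path, the \emph{skeleton}.

From a neighbor $v$ of $F$, the next move is a backtrack with probability $q$, and a backtrack leaves
the walk at $v$. By the Markov property, given the skeletons, the numbers of backtracks erased at their
successive visits to neighbors of $F$ are independent and geometric. Each of them is positive with
probability $q$.

For each $z\in F$ with a neighbor on some skeleton, single out the first visit of a skeleton to a
neighbor of $z$. Let $\xi_z=1$ if at least one backtrack was erased there, and $\xi_z=0$ otherwise. Let
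$\cF$ be generated by the skeletons, the geometric variables which were not singled out, the pasts of
the listed trajectories, and all the other trajectories. Let $\cI'$ be the trace obtained when the
variables singled out are set to zero. Every neighbor of $F$ which belongs to $\cI$ lies on a skeleton,
so $\xi_z$ is defined for all $z\in F'$. The lemma follows.
\end{proof}

Note that $\cI\setminus F=\cI'\setminus F$, so $T$ is $\cF$-measurable. Note also that $F'$ contains
every vacant site of $F$ with a neighbor in $\cI$. For any $\xi\in\{0,1\}^{F'}$, let $\cI^\xi$,
$\cC^\xi$ and $\lambda_x^\xi$ be the objects associated with the configuration $\xi$. We call $\xi$
active if $x$ is active for $\cI^\xi$. Let $\cS_b$ be the set of $z\in F'$ such that
\begin{equation}\label{def-S}
P\phi(z)\ge n^{-1/5}\quad\text{for every active $\xi$ and every ground state $\phi$ of }\cC^\xi\cap\hB_x .
\end{equation}
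Since all configurations enter this definition, $\cS_b$ is $\cF_b$-measurable.

\begin{lemma}\label{lem-rich}
There is a deterministic sequence $m_n$, with $m_n/\log n\to\infty$, such that
$\max_b|\cS_b|\ge m_n$ whenever $x$ is active and regular.
\end{lemma}
\begin{proof}
Let $a=a(x)$. Let $\cI^+$ be the union of $\cI$ and of its neighbors. Write $\cE^+(f)$ for the part of
$\cE(f)$ coming from the edges with an endpoint in $\cI^+$.

\emph{Step 1: thickening the obstacles is harmless.} A ground state $f_0$ of $\cC\cap B(x,2R_0)$ is
near-optimal at $x$. By Corollary \ref{cor-regular}(b), $\|f_0-\varphi_a\|=o(1)$. In particular
$B(a,3\varrho)\subset B(x,3R_0)$. As $f_0$ vanishes on $\cI$, we also get
$|\cI^+\cap D(a,\varrho+1)|=o(\varrho^d)$. Since $\varphi$ is Lipschitz, every near-optimal $f$ satisfies
\begin{equation}\label{small-energy}
\cE^+(f)\le2\cE(f-\varphi_a)+C\varrho^{-d-2}\,|\cI^+\cap D(a,\varrho+1)|=o(\varrho^{-2}).
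\end{equation}
Now $\cE(f_0\1_{\cI^+})\le2\|f_0\1_{\cI^+}\|^2\le4d\,\cE^+(f_0)=o(\varrho^{-2})$. Set
$\Lambda:=\hB_x\setminus\cI^+$. Using $f_0\1_\Lambda$ as a test function, and Corollary
\ref{cor-regular}(a), we obtain
\[
\lambda:=\lambda(\Lambda)=(\mu+o(1))\varrho^{-2}.
\]
So the ground state $\psi$ of $\Lambda$ is near-optimal at $x$.

\emph{Step 2: the killing is spread over many sites.} Let $k(z):=P\psi(z)\1\{z\notin\Lambda\}$. Then
$(1-P)\psi=\lambda\psi-k$ on $\Z^d$. Let $0\le\chi\le1$ be a cutoff function with Lipschitz constant
$C/\varrho$, equal to $1$ on $B(a,2\varrho)$ and supported in $B(a,3\varrho)$. Since
$\cE(\chi,\varphi_a)=0$,
\[
\langle\chi,k\rangle=\lambda\langle\chi,\psi\rangle-\cE(\chi,\psi-\varphi_a)
\ge c\varrho^{d/2-2}-C\varrho^{d/2-1}\,o(\varrho^{-1}).
\]
Let $W:=\{z\in B(a,3\varrho):k(z)\ge\varrho^{-d-1}\}$. The sites outside $W$ contribute
$O(\varrho^{-1})$ to $\langle\chi,k\rangle$, so $\sum_{z\in W}k(z)\ge c\varrho^{d/2-2}$. On the other hand,
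$W\subset\cI^+$ and $\psi$ vanishes on $W$. By \eqref{small-energy},
\[
\sum_{z\in W}k(z)^2\le\frac1{2d}\sum_{z\in W}\sum_{v\sim z}\psi(v)^2\le\cE^+(\psi)=o(\varrho^{-2}).
\]
The Cauchy--Schwarz inequality shows that $|W|/\varrho^{d-2}\to\infty$. By \eqref{rho-bounds},
$|W|/\log n\to\infty$, at a deterministic rate.

\emph{Step 3: $W\cap F_b\subset\cS_b$ for every $b$.} Let $z\in W\cap F_b$. It has a neighbor
$v\in\Lambda$ with $\psi(v)\ge\varrho^{-d-1}$. Since $v\notin\cI^+$, the site $z$ is vacant. As
$z\in\cI^+$, it belongs to $F'$.

Let $\xi$ be active, and let $\phi$ be a ground state of $\cC^\xi\cap\hB_x$. It vanishes on $\cI'$, and
each site of $\cI\setminus\cI'$ has a neighbor in $\cI'$. So $\phi$ is admissible, and hence
near-optimal at $x$. By Corollary \ref{cor-regular}(b), $\langle\phi,\psi\rangle\ge1/2$. Next,
$\cI^\xi\subset\cI^+$, and $\cC^\xi$ is a union of components of the complement of $\cI^\xi$. Therefore
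$\phi\ge P\phi\ge P_\Lambda\phi$ on $\Lambda$. We iterate this with the operator $(1+P_\Lambda)/2$,
whose spectrum is nonnegative. For all $t$,
\[
\phi(v)\ge\Big(\frac{1+P_\Lambda}2\Big)^t\phi\,(v)\ge\frac12\Big(1-\frac\lambda2\Big)^t\psi(v)
-\Big(1-\frac{\lambda_2(\Lambda)}2\Big)^t .
\]
By Corollary \ref{cor-regular}(a), $\lambda_2(\Lambda)-\lambda\ge c_0\varrho^{-2}/2$. Taking
$t=\lceil C\varrho^2\log\varrho\rceil$ with $C$ large, we get $\phi(v)\ge\varrho^{-C'}$. Hence
$P\phi(z)\ge\phi(v)/(2d)\ge n^{-1/5}$, which is \eqref{def-S}.

The $3^d$ sets $F_b$ cover $W$, and the lemma follows.
\end{proof}

\subsection{A relative form of Sperner's inequality}
The next lemma is proved by Lubell's random chain argument \cite{Lu66}.

\begin{lemma}\label{lem-sperner}
Let $\mathsf P$ be the product Bernoulli measure with parameter $q$ on $\{0,1\}^m$. Let $\cA$ and $\cD$
be disjoint sets, such that every configuration strictly below an element of $\cA$ belongs to $\cD$.
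If $\eps$ is small enough and $\eps^2qm\ge1$, then
\[
\mathsf P(\cA)\le C\eps\,\mathsf P(\cD)+e^{-\eps^2qm/2}.
\]
\end{lemma}
\begin{proof}
Let $b_k:=\binom mkq^k(1-q)^{m-k}$, and let $\xi^0<\dots<\xi^m$ be a uniformly chosen maximal chain.
Then $\mathsf P(\cA)$ is the expectation of $\sum_kb_k\1\{\xi^k\in\cA\}$, and likewise for $\cD$. The
levels $k<(1-\eps)qm$ have total weight at most $e^{-\eps^2qm/2}$, by Chernoff's bound. If
$k\ge(1-\eps)qm$ and $k-1/\eps\le j\le k$, then $j\ge(1-2\eps)qm$, so
\[
\frac{b_{j-1}}{b_j}=\frac{j(1-q)}{(m-j+1)q}\ge1-C\eps .
\]
Hence $b_k\le C\eps\sum_{j<k}b_j$ for such $k$. Finally, the chain meets $\cA$ at most once, and if
$\xi^k\in\cA$, then $\xi^j\in\cD$ for all $j<k$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-hazard}}
Fix $b$, and condition on $\cF_b$ and on the variables $\xi_z$ with $z\notin\cS_b$. Let
$\cA\subset\{0,1\}^{\cS_b}$ be the set of active configurations with $|\lambda_x^\xi-T|\le\delta$, and
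$\cD$ the set of active configurations with $\lambda_x^\xi<T-\delta$.

Let $\xi\in\cA$ and $\xi'<\xi$. Then $\cC^\xi\subset\cC^{\xi'}$, so $\xi'$ is active. Choose $z\in\cS_b$
with $\xi_z=1$ and $\xi'_z=0$. Let $\phi$ be a ground state of $\cC^\xi\cap\hB_x$, and set $p:=P\phi(z)$.
Then $\phi(z)=0$ and $n^{-1/5}\le p\le1$. The site $z$ has a neighbor in $\cC^\xi$, so
$z\in\cC^{\xi'}$. The test function $\phi+p\1_{\{z\}}$ gives
\[
1-\lambda_x^{\xi'}\ge\frac{1-\lambda_x^\xi+2p^2}{1+p^2}\ge1-\lambda_x^\xi+\frac{p^2}2 .
\]
Since $p^2/2>2\delta$, we have $\xi'\in\cD$. So Lemma \ref{lem-sperner} applies. On the event
$\{|\cS_b|\ge m_n\}$, we use it with $\eps:=(\log n/m_n)^{1/3}\to0$, for which
$e^{-\eps^2qm_n/2}\le n^{-3d}$. Taking expectations,
\[
\PP\big(|\cS_b|\ge m_n,\ x\text{ is active},\ |\lambda_x-T|\le\delta\big)\le
C\eps\,\PP\big(x\text{ is active},\ \lambda_x<T-\delta\big)+n^{-3d}.
\]
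It remains to sum over $b$ and to use Lemma \ref{lem-rich}. \qed

\section{Localization}\label{sec-loc}
\subsection{A single island}
Set $z_*:=(1-\lambda^{(1)})^n$. Let $x\in\LL$ with $0\notin B_x$, and recall \eqref{def-A}. If $A_x$ is
not identically zero, it decreases continuously from $\infty$ to $0$ on $(-\infty,1]$. We then define
$T_x^0$ by
\[
A_x(T_x^0)=\max\big(Z^{(x)},z_*\big).
\]
Otherwise we set $T_x^0:=-\infty$. Let $T_x:=\min(T_x^0,\lambda^{(2)})$. This variable depends only on
$\cI\setminus B(x,3R_0)$. We say that $x$ is \emph{dominant} if it is active and $\lambda_x<T_x-\delta$.
Since $n-H_x\ge n/2$ in \eqref{def-A},
\begin{equation}\label{slope}
A_x(\lambda)\ge e^{\sqrt n/3}A_x(\lambda')\qquad\text{whenever }0\le\lambda'\le1\text{ and }
\lambda\le\lambda'-\delta .
\end{equation}

\begin{lemma}\label{lem-dominant}
Assume $\cU$ and $\cG$. For any choice of the islands, if an island $x$ is dominant, then $0\in\cC$ and
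$\bQ_n(Y=x)=1-o(1)$. Moreover, the expected number of dominant points under $\PP$ is bounded.
\end{lemma}
\begin{proof}
Since $A_x$ is not identically zero, the origin is joined to $B_x$ by a vacant path of length at most
$n/2$. As $x$ is active, Lemma \ref{lem-connect} shows that $0\in\cC$. Also $x$ is deep, since
$T_x\le\lambda^{(2)}$. By Proposition \ref{prop-path}(a) and \eqref{slope},
\[
Z_n\ge e^{-M}A_x(\lambda_x)\ge e^{\sqrt n/4}\max\big(Z^{(x)},z_*\big).
\]
By \eqref{no-deep}, the walk visits a deep island with $\bQ_n$-probability $1-o(1)$, and then $Y$ is
deep. By Proposition \ref{prop-path}(c), each deep $y\ne x$ has $\bQ_n(Y=y)\le2\exp(R^3-\sqrt n/4)$.
This proves the first claim.

On $\cU\cap\cG$, two dominant points cannot lie in different clusters. Otherwise we could choose both
as islands and contradict the first claim. So there are at most $11^d$ dominant points on this event.
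By Lemma \ref{lem-sparse}, the expected number of dominant points is at most
\[
11^d+\EE[N^2]^{1/2}\,\PP\big((\cU\cap\cG)^c\big)^{1/2}=11^d+o(1). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-loc}: confinement]
Apply Proposition \ref{prop-hazard} with $T=T_x$, and sum over $x$. By Lemma \ref{lem-dominant},
\begin{equation}\label{no-tie}
\PP\big(\text{some active and regular $x$ with $0\notin B_x$ has }|\lambda_x-T_x|\le\delta\big)\to0 .
\end{equation}
We may therefore assume that this event does not occur. We may also assume that $0\in\cC$, that $\cU$,
$\cG$ and \eqref{sharp} hold, and that all points of $\LL$ are regular. Choose the islands by a fixed
rule.

By \eqref{sharp}, $Z_n\ge z_*$. By \eqref{no-deep} and Proposition \ref{prop-path}(d), with
$\bQ_n$-probability $1-o(1)$ the island $Y$ is deep and $H_Y\le n/2$. By Proposition
\ref{prop-path}(a), some deep island $y$ then satisfies
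\[
A_y(\lambda_y)\ge n^{-C}Z_n\ge n^{-C}A_y(T_y^0).
\]
By \eqref{slope}, $\lambda_y\le T_y^0+\delta$. As $y$ is deep, $\lambda_y\le T_y+\delta$. Since we
excluded the event in \eqref{no-tie}, $y$ is dominant. Lemma \ref{lem-dominant} and Proposition
\ref{prop-path}(b),(d) now give
\begin{equation}\label{one-island}
\bQ_n(E_y)=1-o(1),\qquad\text{where }
E_y:=\big\{\tau>n,\ H_y\le\sqrt\theta\,n,\ \cR[H_y,n]\subset\hB_y\big\}.
\end{equation}
Set $x_n:=a(y)$ and $\eps_n:=2\sqrt\theta$. As in the proof of Lemma \ref{lem-rich},
$x_n\in B(y,3R_0)$. So \eqref{eq-conf} follows from \eqref{one-island}. Finally $|x_n|\le Cn$, and by
Lemma \ref{lem-sparse}, for each $\eps>0$ the box $B(0,n^{1-\eps})$ contains no active point with
probability tending to one. Hence $\log|x_n|/\log n\to1$.
\end{proof}

\subsection{The distribution in the ball}
\begin{proof}[Proof of Theorem \ref{thm-loc}: \eqref{eq-bulk} and \eqref{eq-end}]
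We keep the assumptions of the previous proof. Let $\Lambda:=\cC\cap\hB_y$, let $\phi$ be its ground
state, and let $a:=x_n$. By \eqref{one-island}, we may replace $\bQ_n$ by $\bP(\,\cdot\mid E_y)$. Under
this law, given the path up to time $H_y$, the rest of the path is a walk started at some
$v\in\cC\cap B_y$ and conditioned to stay in $\Lambda$ up to time $n$.

The lattice is bipartite, so the spectrum of $P_\Lambda$ is symmetric. By Corollary
\ref{cor-regular}(a), for $w,w'\in\Lambda$,
\[
P_\Lambda^t(w,w')=\beta_y^t\Big(2\phi(w)\phi(w')\1\{w'-w\equiv t\}+O\big(e^{-ct/\varrho^2}\big)\Big).
\]
For $t\ge R$ the error term is at most $e^{-3M}$, whereas $\phi(v)\ge e^{-M}$ by Lemma \ref{lem-lower},
and $|\Lambda|^2\le e^M$. On each parity class, $\sum\phi\ge\sum\phi^2=1/2$. It follows that, for
$\eps_nn\le k\le n-R$, the law of $S_k$ is within $o(1)$ in total variation of
$2\phi(w)^2\1\{w\equiv k\}$. Similarly, the law of $S_n$ is within $o(1)$ of the probability measure
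proportional to $\phi(w)\1\{w\equiv n\}$. As $\phi$ is near-optimal at $y$, $\|\phi-\varphi_a\|=o(1)$,
and \eqref{eq-bulk} follows.

For \eqref{eq-end}, we need $\sum_w|\phi(w)-\varphi_a(w)|=o(\varrho^{d/2})$. The part of this sum over
$D(a,2\varrho)$ is handled by the Cauchy--Schwarz inequality. For the rest, let
$h(w):=(|w-a|/\varrho-1)_+^d$. The function $h\phi$ is admissible and supported in
$\hB_y\setminus D(a,\varrho)$. By Corollary \ref{cor-regular}(b), this set contains $o(\varrho^d)$ points
of $\cT$. So \eqref{outside-T} and \eqref{sob} give $\|h\phi\|^2\le o(\varrho^2)\,\cE(h\phi)$. On the other
hand, the eigenvalue equation gives
\[
\cE(h\phi)=\lambda_y\|h\phi\|^2+\frac1{2d}\sum_{\{w,w'\}:\,w\sim w'}\phi(w)\phi(w')\big(h(w)-h(w')\big)^2
\le\frac C{\varrho^2}\big(1+\|h\phi\|^2\big).
\]
Hence $\|h\phi\|=o(1)$, and
\[
\sum_{w\notin D(a,2\varrho)}\phi(w)\le\|h\phi\|\Big(\sum_{w\notin D(a,2\varrho)}h(w)^{-2}\Big)^{1/2}
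=o(\varrho^{d/2}).
\]
This completes the proofs of Theorem \ref{thm-loc} and of Theorem \ref{thm-dilute}(a).
\end{proof}

\section{The dilute regime}\label{sec-dilute}
In this section $d\ge5$, $\gamma:=\gamma_d$, and $u=u_n$ is as in Theorem \ref{thm-dilute}(b). We need
the following deviation bound. It is contained in \cite{AS20}, where the case $d=6$ is given as a
remark. We include a short proof which covers all $d\ge5$.

\begin{lemma}\label{lem-dev}
For every $\eps>0$ there is $c_\eps>0$ such that, for $t$ large enough,
\[
\bP\big(\cp(\cR_t)\le(1-\eps)\gamma t\big)\le\exp\big(-c_\eps\,t^{1-\frac2{d-2}}\big).
\]
\end{lemma}
\begin{proof}
Let $s:=\lceil Kt^{2/(d-2)}\rceil$ and $m:=\lfloor t/s\rfloor$. For $1\le j\le m$, let
$I_j:=\cR[(j-1)s+\lceil\eps s\rceil,\,js]$, with equilibrium measure $e_j$. Call $j$ good if
\[
\cp(I_j)\ge(1-2\eps)\gamma s\qquad\text{and}\qquad\sum_{i<j}\langle e_i,Ge_j\rangle\le\eps\gamma s .
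\]
Given the walk up to time $(j-1)s$, \eqref{EG} bounds the expectation of the last sum by
$Cst(\eps s)^{1-d/2}\le C_\eps K^{1-d/2}s$. By this and the law of large numbers for the capacity, $j$ is
good with conditional probability at least $1-\eps$, once $K$ and $t$ are large. So at least
$(1-2\eps)m$ indices are good, except with probability $e^{-c_\eps m}$. In that case, \eqref{cap-var}
with $\nu=\sum_{j\text{ good}}e_j$ gives $\cp(\cR_t)\ge(1-2\eps)(1-4\eps)\gamma ms$. Since $ms\sim t$,
the lemma follows after changing $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dilute}(b)]
\emph{Upper bound.} Fix $\eps\in(0,1/2)$, and set $t:=\lceil(d+1)\log n/(\eps\gamma u)\rceil$. The two
assumptions on $u$ say that $ut^{2/(d-2)}\to0$ and $t=o(n)$. By \eqref{def-RI} and Lemma \ref{lem-dev},
for all $x$,
\[
\EE[\bP_x(\tau>t)]\le e^{-(1-\eps)\gamma ut}+\exp\big(-c_\eps t^{1-\frac2{d-2}}\big)
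\le2e^{-(1-\eps)\gamma ut}.
\]
By Markov's inequality and a union bound, with probability $1-O(1/n)$ all $x\in B(0,n)$ satisfy
$\bP_x(\tau>t)\le e^{-(1-2\eps)\gamma ut}$. The Markov property then gives
\begin{equation}\label{dilute-UB}
X_n:=\frac{-\log Z_n}{\gamma un}\ge1-2\eps-o(1).
\end{equation}

\emph{Lower bound.} We use a stationary version of the Blakley--Roy inequality \cite{BR65}. Take now
$t:=\lceil u^{-1/2}\rceil$ and $k:=\lceil n/t\rceil$. Set
\[
\mathsf K(x,y):=\bP_x(\tau>t,\ S_t=y),\qquad w(x):=\sum_y\mathsf K(x,y),\qquad\bar w:=\EE[w(0)].
\]
By \eqref{def-RI} and Jensen's inequality,
$\bar w\ge\exp(-u\bE[\cp(\cR_t)])=\exp(-(1+o(1))\gamma ut)$. In particular $\bar w\to1$. As $w\le1$, the
law $\widehat\PP:=(w(0)/\bar w)\,\PP$ is within $o(1)$ of $\PP$ in total variation.

Let $(W_j)$ be the Markov chain started at $0$ with kernel $\mathsf K(x,y)/w(x)$, and let $\mathsf E$
denote expectation over this chain. Then $Z_n\ge\mathsf E[\prod_{j<k}w(W_j)]$. The kernel $\mathsf K$ is
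symmetric and $\PP$ is translation invariant. So the environment seen from $W_j$ is stationary under
$\widehat\PP$. Using Jensen's inequality twice,
\[
\widehat\EE[-\log Z_n]\le k\,\widehat\EE\Big[\log\frac1{w(0)}\Big]\le k\log\frac1{\bar w}
\le(1+o(1))\gamma un .
\]
Thus $X_n\ge0$ and $\widehat\EE[X_n]\le1+o(1)$. For every $\eps$, \eqref{dilute-UB} holds with
$\widehat\PP$-probability tending to one. Therefore $X_n\to1$ in probability under $\widehat\PP$, hence
under $\PP$ and under $\PP_0$.
\end{proof}

\end{document}
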